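\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{{\bf F}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Gm}{{\bf G}_{\rm m}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Jac}{{\rm Jac}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[lem]{Remark}

\begin{document}

\title{Class groups of large rank in function fields of fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a global function field of characteristic~$p$, and let $d,m\geq 2$
be integers. We prove that the $m$-rank of the class group is unbounded among
the extensions of~$K$ of degree~$d$ with the same field of constants. If $p^2$
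does not divide~$m$, then the rank is infinitely often $\gg g/\log g$, where
$g$ is the genus.
\end{abstract}

\section{Introduction}

Let $k=\F_q$ be a finite field of characteristic~$p$. For a function field~$L$
in one variable with field of constants~$k$, let $g_L$ be its genus and
$\Pic^0(L)$ its group of divisor classes of degree zero. This is the group of
$k$-points of the Jacobian. The {\em $m$-rank} $\rk_m G$ of a finite abelian
group~$G$ is the largest~$r$ such that $G$ contains a copy of~$(\Z/m\Z)^r$.

A folklore conjecture, implied by the Cohen--Lenstra heuristics, says that for
all $d,m\geq 2$ the $m$-rank of the class group is unbounded among number
fields of degree~$d$ (see~\cite[Conj.~1.1]{gg} and the
survey~\cite{gl:survey}). When $m$ divides~$d$, this follows from class field
theory. The conjecture is open already for $d=2$ and $m=3$.

The analogous problem for extensions of~$k(t)$, with $k$ fixed, has been
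approached in three ways. The explicit constructions of
Friesen~\cite{friesen}, Pacelli~\cite{pacelli} and Lee and
Pacelli~\cite{lee-pacelli} produce subgroups whose rank is bounded in terms
of~$d$. The theorems of Achter~\cite{achter} and of Ellenberg, Venkatesh and
Westerland~\cite{evw} give large ranks in degree two, but need $q$ to be large
in terms of the rank. Gillibert and Levin~\cite[\S1.3]{gl:elliptic} obtained
unbounded ranks over a fixed~$k$ for certain pairs~$(d,m)$, such as $(3,2)$,
from Ulmer's elliptic curves of large rank~\cite{ulmer}. We settle the problem
for all $d$ and~$m$, over every global function field.

\begin{thm}\label{thm:main}
Let $K$ be a function field in one variable with field of constants~$k$, and
let $d,m\geq2$. Fix a place~$v$ of~$K$ and an \'etale $K_v$-algebra~$A$ of
degree~$d$. Let $\mathcal F$ be the set of separable extensions $L/K$ of
degree~$d$ with field of constants~$k$ such that $L\otimes_K K_v\cong A$. \\
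(i) The number $\rk_m\Pic^0(L)$ is unbounded as $L$ runs
through~$\mathcal F$. \\
(ii) If $p^2\nmid m$, then there is a constant $c>0$ such that
$$\rk_m\Pic^0(L)\geq c\,\frac{g_L}{\log g_L}$$
for fields $L\in\mathcal F$ of arbitrarily large genus.
\end{thm}

For example, every finite abelian group embeds in the group of $k$-points of
the Jacobian of some hyperelliptic curve over~$k$. This answers the analogue
over~$k$ of~\cite[Question~3.5]{gl:pulling}. We deduce
Theorem~\ref{thm:main} from the following result, in which the Galois group is
also prescribed.

\begin{thm}\label{thm:rational}
Let $m\geq 2$. Let $L_0/k(t)$ be a separable extension of degree $d\geq2$,
with field of constants~$k$ and unramified at~$\infty$. Let $S$ be a finite set
of finite places of~$k(t)$. Then statements (i) and~(ii) above hold for the
set of separable extensions $L/k(t)$ of degree~$d$ with field of constants~$k$
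that have the same completions above~$S$ as~$L_0$, and whose Galois closure
has the same permutation group as that of~$L_0$.
\end{thm}

Brumer and Silverman~\cite{brumer-silverman} asked whether, for a
prime~$\ell$, the $\ell$-rank of the class group of a number field of fixed
degree and discriminant~$D$ is $O(\log|D|/\log\log|D|)$. The corresponding
bound for function fields is $O(g/\log g)$. Statement~(ii) shows that this
order of growth is attained for every degree and every prime~$\ell$.

Both theorems are proved in Section~\ref{sec:proof}. We substitute for~$t$ an
additive polynomial whose roots form a large subspace~$V$ of~$\F_{q^n}$. Up to
isogeny, the new Jacobian contains abelian varieties~$B_\beta$ indexed by the
nonzero $\beta\in V$. The point is that all the~$B_\beta$, for all~$n$, are
fibers of a single abelian scheme over a curve. By Weil's bound, a positive
proportion of them have a point of order~$m$ over~$\F_{q^n}$. We take the
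traces of these points down to~$k$ and show that many of the traces are
independent. The last step needs separate arguments when $p$ divides~$m$.

Such substitutions, and the resulting decompositions by characters, are
classical. They were used by Pries and Ulmer~\cite{pries-ulmer} to obtain
large Mordell--Weil ranks, and by Griffon~\cite{griffon}, who combined them
with equidistribution to estimate special values of $L$-functions. For the
particular curves $y^d=x^{q^n}-x$, many factors of the class number prime
to~$p$ can be read off from the Gauss sums of Davenport and
Hasse~\cite{davenport-hasse}. Our argument uses no formula for a zeta
function, and so applies to any~$L_0$ as above. We do not know whether (ii)
holds when $p^2\mid m$, and the method gives nothing for number fields.

Section~\ref{sec:covers} sets up the covers, and Section~\ref{sec:torsion}
contains the results on torsion points that we need. Notation, once
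introduced, stays in force to the end of the article.

\section{Certain Artin--Schreier covers}\label{sec:covers}

Let $L_0$ be as in Theorem~\ref{thm:rational}. Let $C$ be the smooth
projective curve with function field~$L_0$, and let $g$ be its genus. Then
$t\colon C\to\PP^1$ has degree~$d$ and is \'etale above~$\infty$. We write
$k_n=\F_{q^n}$, and we let $F$ be the $q$-power Frobenius, acting on~$\kbar$
and on $\kbar$-points. Automorphisms of curves act on Jacobians by pullback.

\begin{lem}\label{lem:curves}
Let $\varphi$ be a separable additive polynomial over a field containing~$k$.
The fiber product
$$C_\varphi=\{(P,x)\in C\times\PP^1 : \varphi(x)=t(P)\}$$
is a smooth, geometrically connected curve of genus
$g+(\deg\varphi-1)(g+d-1)$. Over an algebraic closure, $C_\varphi\to C$ is
Galois with group $\ker\varphi$, totally ramified above the $d$ poles of~$t$
and unramified elsewhere.
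\end{lem}

\begin{proof}
The map~$\varphi$ is \'etale over the affine line and $t$ is \'etale
above~$\infty$. So near each of its points, $C_\varphi$ is \'etale over $C$ or
over~$\PP^1$, and hence is smooth. It has only one point above each pole
of~$t$, so it is geometrically connected. The group $\ker\varphi$ acts by
translating~$x$, and the last assertion follows.

The map $x\colon C_\varphi\to\PP^1$ has degree~$d$. Its different is the
pullback of the different of~$t$, which has degree $2g-2+2d$. The
Riemann--Hurwitz formula now gives the genus.
\end{proof}

The next lemma is standard.

\begin{lem}\label{lem:kernel}
Let $\pi\colon Y\to X$ be a Galois cover of smooth projective connected curves
over~$\kbar$, with group~$G$. The kernel of $\pi^*\colon\Pic(X)\to\Pic(Y)$
embeds in ${\rm Hom}(G,\kbar^\times)$. In particular, $\pi^*$ is injective if
$G$ is a $p$-group.
\end{lem}

\begin{proof}
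If $\pi^*D={\rm div}(f)$, send the class of~$D$ to the character
$\sigma\mapsto\sigma(f)/f$. If this character is trivial, then $f$ is a
function on~$X$ with divisor~$D$.
\end{proof}

For $\beta\neq0$, let $D_\beta$ be the curve~$C_\varphi$ with
$\varphi(y)=(y^p-y)/\beta$. Let $\rho$ be its automorphism $y\mapsto y+1$, and
put
$$B_\beta=(\rho-1)\Jac(D_\beta).$$
The endomorphism $1+\rho+\cdots+\rho^{p-1}$ kills~$B_\beta$. Hence $\rho-1$ is
an isogeny of~$B_\beta$, and $B_\beta=(\rho-1)^2\Jac(D_\beta)$. Also,
$\Jac(D_\beta)$ is isogenous to $\Jac(C)\times B_\beta$.

Let $s$ be a positive integer, to be chosen in Section~\ref{sec:proof}. For a
multiple $n>s$ of~$s$, put
$$\tau_n(x)=x+x^{q^s}+x^{q^{2s}}+\cdots+x^{q^{n-s}}.$$
Its set of roots~$V_n$ is the kernel of the trace from $k_n$ to~$k_s$, and has
$q^{n-s}$ elements. Let $C_n=C_{\tau_n}$, let $J_n$ be its Jacobian, and let
$g_n$ be its genus. For fixed~$s$, Lemma~\ref{lem:curves} gives
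\begin{equation}\label{eqn:genus}
g_n\asymp q^n .
\end{equation}
For $a\in V_n$, let $\sigma_a$ be the automorphism $x\mapsto x+a$ of~$C_n$.

\begin{prop}\label{prop:maps}
There are a perfect bilinear pairing
$\langle\ ,\ \rangle\colon V_n\times V_n\to\F_p$ and, for each nonzero
$\beta\in V_n$, a map $\pi_\beta\colon C_n\to D_\beta$ with the following
properties. \\
(a) The map $\pi_\beta$ is defined over~$k(\beta)$, and its conjugate by~$F$
is~$\pi_{F\beta}$. \\
(b) We have $\sigma_a\pi_\beta^*=\pi_\beta^*\rho^{\langle\beta,a\rangle}$ for
all $a\in V_n$. \\
(c) The map $\pi_\beta^*\colon\Jac(D_\beta)(\kbar)\to J_n(\kbar)$ is
injective. \\
(d) The operator $\nu_\beta=\sum_{\langle\beta,a\rangle=0}\sigma_a$ acts on
$\pi_\beta^*B_\beta$ as multiplication by $q^{n-s}/p$, and kills
$\pi_{\beta'}^*B_{\beta'}$ if $\beta'\notin\F_p\beta$.
\end{prop}

\begin{proof}
Let $\beta\in V_n$, and put $z_i=\beta^{q^{-si}}x$ for $0\leq i<n/s$. Then
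$\sum z_i=0$ because $\beta$ has trace zero, so
$$\beta\tau_n(x)=\sum_i\big(z_i^{q^{si}}-z_i\big).$$
Now $z^{p^e}-z=y^p-y$ for $y=z+z^p+\cdots+z^{p^{e-1}}$. Hence there is an
additive polynomial $y_\beta\in k(\beta)[x]$ with
$$y_\beta^p-y_\beta=\beta\tau_n.$$
It is the only solution with constant term zero. Therefore it is $\F_p$-linear
in~$\beta$, and its conjugate by~$F$ is~$y_{F\beta}$.

For $a\in V_n$, put $\langle\beta,a\rangle=y_\beta(a)$, which lies in~$\F_p$.
If $\beta\neq0$, then $y_\beta$ has degree $q^{n-s}/p$, and so cannot vanish
on all of~$V_n$. Thus the pairing is perfect.

Put $\pi_\beta(P,x)=(P,y_\beta(x))$. Then (a) and~(b) are clear. Over~$\kbar$,
the map~$\pi_\beta$ is the quotient by the $p$-group
$\beta^\perp=\{a:\langle\beta,a\rangle=0\}$, so (c) follows from
Lemma~\ref{lem:kernel}. The first half of~(d) follows from~(b). If
$\beta'\notin\F_p\beta$, then $\langle\beta',\ \rangle$ maps $\beta^\perp$
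onto~$\F_p$. So $\nu_\beta\pi_{\beta'}^*$ is a multiple of
$\pi_{\beta'}^*(1+\rho+\cdots+\rho^{p-1})$, which kills~$B_{\beta'}$.
\end{proof}

Let $L_n=k(C_n)$. It is a separable extension of~$k(x)$ of degree~$d$, with
field of constants~$k$. To compare it with~$L_0$, we identify $k(x)$
with~$k(t)$ by renaming the variable.

\begin{lem}\label{lem:local}
The Galois closures of $L_n/k(x)$ and of $L_0/k(t)$ have the same permutation
group. Suppose that $s$ is sufficiently large, that it is divisible by the
degree of every place in~$S$, and that $n/s\equiv1\bmod p$. Then the two
extensions also have the same completions above~$S$.
\end{lem}

\begin{proof}
The Galois closure of~$L_0$ is unramified at~$\infty$, while the extension
of~$k(t)$ defined by $\tau_n(x)=t$ is totally ramified there. So the two are
linearly disjoint, which proves the first claim.

Write $L_0=k(t)[Y]/(H(t,Y))$, with $H\in k[t,Y]$ monic and separable in~$Y$.
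Then $L_n=k(x)[Y]/(H(\tau_n(x),Y))$. In the completion of~$k(x)$ at $w\in S$,
write $x=\omega+x_0$, with $\omega\in k_s$ and $w(x_0)\geq1$. Since $n/s=1$
in~$k$, we have
$$\tau_n(x)=x+x_0^{q^s}+x_0^{q^{2s}}+\cdots+x_0^{q^{n-s}}.$$
Thus $w(\tau_n(x)-x)\geq q^s$. By Krasner's lemma, $H(\tau_n(x),Y)$ and
$H(x,Y)$ define the same algebra over the completion once $s$ is large, with a
bound independent of~$n$.
\end{proof}

\section{Some results on torsion points}\label{sec:torsion}

Call a nonzero $\beta\in V_n$ {\em good} (for~$n$) if there is a point
$\eta_\beta\in\Jac(D_\beta)(k_n)$ such that $(\rho-1)^2\eta_\beta$ has order
exactly~$m$.

\begin{prop}\label{prop:good}
There is an integer $s_0\geq1$ with the following property. For each
multiple~$s$ of~$s_0$ there is a constant $c_1>0$ such that, for all large
multiples $n$ of~$s$, at least $c_1q^n$ elements of~$V_n$ are good.
\end{prop}

\begin{proof}
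Let $b$ be the coordinate on~$\Gm$. By the argument of
Lemma~\ref{lem:curves}, the curves~$D_\beta$ are the fibers of a smooth
projective curve over~$\Gm$, with generic fiber~$D_b$. Its relative
Jacobian~$\mathcal J$ is an abelian scheme on which $\rho$ acts.

We use the Deuring--Shafarevich formula~\cite{subrao}: if $Y\to X$ is a cyclic
cover of degree~$p$ with $e$ branch points, over an algebraically closed field
of characteristic~$p$, then the $p$-ranks satisfy
$$\gamma_Y-1=p(\gamma_X-1)+e(p-1).$$
It shows that $B_b$ has $p$-rank $(p-1)(\gamma_C+d-1)\geq1$. So $B_b$ has
geometric points of every order, including orders divisible by~$p$. Hence
there are a finite, possibly inseparable, extension~$M$ of~$k(b)$ and a point
$\eta\in\mathcal J(M)$ such that $\eta'=(\rho-1)^2\eta$ has order~$m$.

Choose a place of~$M$ at which $b$ vanishes, and let $s_0$ be its degree
over~$k$. Suppose that $s_0\mid s$. Completing at this place embeds $M$ in a
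Laurent series field~$k_s((z))$. There the series
$u=-\sum_{i\geq0}b^{q^{si}}$ converges, and
$$u^{q^s}-u=b.$$
Let $M'$ be the subfield generated by $M$, $k_s$ and~$u$. It is a finite
extension of~$k_s(b)$. Its field of constants is~$k_s$, because it lies
in~$k_s((z))$. So $M'$ is the function field of a smooth, projective,
geometrically connected curve~$Z$ over~$k_s$.

Away from the zeros and poles of~$b$, the point~$\eta$ extends to a section of
the pullback of~$\mathcal J$ to~$Z$. For each prime $\ell\mid m$, the section
$(m/\ell)\eta'$ is nonzero, and so vanishes at only finitely many points. Let
$Z^\circ$ be the complement in~$Z$ of these points and of the zeros and poles
of~$b$.

Let $P\in Z^\circ(k_n)$. Then $\beta=b(P)=u(P)^{q^s}-u(P)$ is a nonzero
element of~$V_n$, and the point $\eta_\beta=\eta(P)$ shows that it is good. By
Weil's bound, $|Z^\circ(k_n)|=q^n+O(q^{n/2})$. Each~$\beta$ comes from at most
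$[M':k_s(b)]$ points~$P$, and the proposition follows.
\end{proof}

The remaining two lemmas are needed because $p$ may divide~$m$. Let $j\neq p$
be a prime, and put
$$\Phi_j(X)=1+X^s+\cdots+X^{s(j-1)}\in\F_p[X].$$
Then $V_{sj}$ is the kernel of~$\Phi_j(F)$ on~$\kbar$. The $s$-th power of any
root of~$\Phi_j$ is a primitive $j$-th root of unity. In particular, the
polynomials~$\Phi_j$ are pairwise coprime. Call $\beta\in V_{sj}$ {\em free}
if every $f\in\F_p[X]$ with $f(F)\beta=0$ is a multiple of~$\Phi_j$.

\begin{lem}\label{lem:free}
Suppose that $s_0\mid s$. For every sufficiently large prime~$j$, some element
of~$V_{sj}$ is both good and free.
\end{lem}

\begin{proof}
Let $e$ be the order of~$p$ modulo~$j$, so that $p^e>j$. Each irreducible
factor~$f$ of~$\Phi_j$ has degree at least~$e$, so there are at most $sj/e$
such factors. An element that is not free is killed by $(\Phi_j/f)(F)$ for
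some~$f$, and the kernel of this operator has at most $|V_{sj}|q^{-e}$
elements. So the proportion of elements that are not free is at most
$sj/(eq^e)<s/e$, which tends to zero as $j$ grows. By
Proposition~\ref{prop:good}, the proportion of good elements is at least~$c_1$
for large~$j$.
\end{proof}

\begin{lem}\label{lem:blocks}
Suppose that $p\nmid n/s$. Let $W_1$ be the largest subspace of
$W=J_n(\kbar)[p]$ on which $F-1$ is nilpotent, and put $h=g+d$. Then
$$\rk_p J_n(k)\geq\frac{\dim W_1}{sph^3}.$$
\end{lem}

\begin{proof}
Write $V=V_n$. We first show that $\dim W^V\leq h$. Let $E=\kbar(C_n)$. We
have $H^1(V,E^\times)=0$ by Hilbert's Theorem~90, and $H^2(V,\kbar^\times)=0$
because $\kbar^\times$ is uniquely $p$-divisible. Hence
$H^1(V,E^\times/\kbar^\times)=0$, and every $V$-invariant divisor class
contains a $V$-invariant divisor. Such a divisor is the sum of the pullback of
a divisor of degree zero on~$C$ and a combination of the $d$ ramified points.
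By Lemma~\ref{lem:kernel}, the group of invariant classes is therefore an
extension of a group with $d$ generators by~$\Jac(C)(\kbar)$. So its
$p$-torsion has dimension at most $g+d$.

The operator $\Theta=F^n-1$ commutes with~$V$, since $V\subset k_n$. Let $W_0$
be the largest subspace of~$W$ on which $\Theta$ is nilpotent. It is a module
over $R=\F_p[V]$, which is a self-injective local ring, and we let $\m$ be the
maximal ideal of~$R$. The injective hull of~$W_0$ is~$R^{h'}$, where
$h'=\dim W_0^V\leq h$.

Extend~$\Theta$ from $W_0$ to a matrix acting on~$R^{h'}$. This matrix acts on
$(R^{h'})^V=W_0^V$ through its reduction modulo~$\m$, so that reduction is
nilpotent. Thus the entries of~$\Theta^h$ lie in~$\m$. There are at most $h^2$
entries, and the $p$-th power of every element of~$\m$ is zero, because $V$
has exponent~$p$. So any product of $ph^2$ entries vanishes, and
$\Theta^{ph^3}=0$ on~$W_0$.

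Let $p^e$ be the exact power of~$p$ that divides~$n$; then $p^e\leq s$. On
$W_1\subset W_0$, the operator~$\Theta$ is $(F-1)^{p^e}$ times an invertible
polynomial in~$F$. So the Jordan blocks of~$F$ on~$W_1$ have size at
most~$sph^3$. The number of these blocks is $\rk_pJ_n(k)$.
\end{proof}

The use of the $\F_p[V]$-module structure above is in the spirit of
Nakajima's equivariant form of the Deuring--Shafarevich
formula~\cite{nakajima}. What matters here is that the bound on the Jordan
blocks does not depend on~$n$.

\section{Proofs of Theorems~\ref{thm:rational} and~\ref{thm:main}}
\label{sec:proof}

Fix a multiple~$s$ of~$s_0$ to which Lemma~\ref{lem:local} applies. Whenever
$n>s$ and $n/s\equiv1\bmod p$, the field~$L_n$ belongs to the set described in
Theorem~\ref{thm:rational}, and $\Pic^0(L_n)=J_n(k)$.

We shall use the following observation twice. Suppose that $\xi_1,\dots,\xi_r$
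lie in a finite abelian group~$G$, and that $\sum c_i\xi_i=0$ forces $m$ to
divide every~$c_i$. Then the group they generate maps onto~$(\Z/m\Z)^r$, and
so $\rk_mG\geq r$.

\begin{proof}[Proof of Theorem~\ref{thm:rational}(i)]
Let $r\geq1$. By Dirichlet's theorem and Lemma~\ref{lem:free}, we may choose
distinct primes $j_1,\dots,j_r$, all congruent to~$1$ modulo~$p$, and elements
$\beta_i\in V_{sj_i}$ that are good and free. Put $n=sj_1\cdots j_r$. Then
$n/s\equiv1\bmod p$, and $V_{sj_i}\subset V_n$ by transitivity of the trace.
The point $\pi_{\beta_i}^*\eta_{\beta_i}$ of~$J_n$ is defined over~$k_{sj_i}$,
so
$$\xi_i=\sum_{e=0}^{sj_i-1}F^e\big(\pi_{\beta_i}^*\eta_{\beta_i}\big)$$
lies in~$J_n(k)$. By Proposition~\ref{prop:maps}(a), the term with index~$e$
lies in the image of~$\pi^*_{F^e\beta_i}$.

Let $U_i\subset V_n$ be the $\F_p$-span of the elements~$F^e\beta_i$. Since
$\beta_i$ is free, $U_i\cong\F_p[X]/(\Phi_{j_i})$. So the values of a linear
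form on $F^e\beta_i$, for $0\leq e<sj_i$, may be prescribed at will, provided
that they sum to zero as $e$ runs through each residue class modulo~$s$. The
sum of the~$U_i$ is direct, because the $\Phi_{j_i}$ are pairwise coprime.

The pairing is perfect and $j_i\geq3$. Hence there are $a_i,a_i'\in V_n$ that
pair to zero with every~$U_l$ for $l\neq i$, and satisfy, for $0\leq e<sj_i$,
$$
\langle F^e\beta_i,a_i\rangle=
\begin{cases}1&e=0,\\-1&e=s,\\0&\text{otherwise,}\end{cases}
\qquad
\langle F^e\beta_i,a_i'\rangle=
\begin{cases}1&e=0,\\-1&e=2s,\\0&\text{otherwise.}\end{cases}
$$
Put $\epsilon_i=(\sigma_{a_i}-1)(\sigma_{a_i'}-1)$. By
Proposition~\ref{prop:maps}(b), $\epsilon_i$ kills the image
of~$\pi^*_{F^e\beta_l}$ unless $l=i$ and $e=0$. Thus $\epsilon_i\xi_l=0$ for
$l\neq i$, while
$$\epsilon_i\xi_i=\pi_{\beta_i}^*(\rho-1)^2\eta_{\beta_i}.$$
This point has order~$m$, by Proposition~\ref{prop:maps}(c).
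Applying~$\epsilon_i$ to a relation $\sum c_l\xi_l=0$ therefore gives
$m\mid c_i$. So $\rk_mJ_n(k)\geq r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rational}(ii)]
Let $n$ be large, with $n/s\equiv1\bmod p$. All but $O(q^{n/2})$ elements
$\beta\in k_n$ satisfy $k(\beta^{p-1})=k_n$, and for these the $n$ lines
$\F_p\cdot F^e\beta$, $0\leq e<n$, are distinct. So by
Proposition~\ref{prop:good} there are good elements $\beta_1,\dots,\beta_N$
of~$V_n$, with
$$N\gg q^n/n,$$
such that the $nN$ lines $\F_p\cdot F^e\beta_i$ are all distinct.
By~(\ref{eqn:genus}), $N\gg g_n/\log g_n$.

The $m$-rank is the minimum of the $m'$-ranks, as $m'$ runs through the prime
powers that exactly divide~$m$. So it suffices to show that
$\rk_{m'}J_n(k)\gg N$ for each such~$m'$. As $\beta_i$ is good,
$B_{\beta_i}(k_n)$ contains a point~$\zeta_i$ of order~$m'$.

Suppose first that $m'$ is prime to~$p$. Put
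$$\xi_i=\sum_{e=0}^{n-1}F^e\big(\pi_{\beta_i}^*\zeta_i\big)\in J_n(k).$$
By Proposition~\ref{prop:maps}(d), $\nu_{\beta_i}\xi_l=0$ for $l\neq i$, and
$\nu_{\beta_i}\xi_i$ is a power of~$p$ times $\pi_{\beta_i}^*\zeta_i$. The
latter point has order~$m'$. Hence $\rk_{m'}J_n(k)\geq N$.

Since $p^2\nmid m$, the only other case is $m'=p$. For an abelian variety~$B$,
write $T_pB=\varprojlim B(\kbar)[p^i]$. By Proposition~\ref{prop:maps}(c)
and~(d), the space $T_pJ_n\otimes\Q_p$ contains the direct sum of the $nN$
spaces $T_pB_{F^e\beta_i}\otimes\Q_p$. For fixed~$i$, these are permuted
cyclically by~$F$. So the characteristic polynomial of~$F$ on~$T_pJ_n$ is
divisible in~$\Z_p[X]$ by
$$\prod_{i=1}^N\det\big(X^n-F^n\mid T_pB_{\beta_i}\big).$$
Each factor vanishes modulo~$p$ at $X=1$, because $F^n$ fixes~$\zeta_i$. As
$T_pJ_n/pT_pJ_n\cong W$, we get $\dim W_1\geq N$. Lemma~\ref{lem:blocks} now
gives $\rk_pJ_n(k)\geq N/(sph^3)$.
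\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\omega\in K_v$ be a constant that generates the residue field over~$k$,
and let $z$ be a uniformizer. Choose $t\in K$ congruent to $\omega+z$
modulo~$z^2$. The minimal polynomial of~$\omega$ over~$k$, evaluated at~$t$,
is then a uniformizer. So $v$ lies above a finite place~$w$ of~$k(t)$ with
$k(t)_w=K_v$. Moreover, $t$ is not a $p$-th power, so $K/k(t)$ is separable.
Let $\delta$ be its degree, and choose a finite place $w'\neq w$ of~$k(t)$
that is unramified in~$K$.

By weak approximation and Krasner's lemma, there is a separable extension
$L_0/k(t)$ of degree~$d$ that has completion~$A$ at~$w$, is totally ramified
at~$w'$, and splits completely at~$\infty$. Total ramification forces its
field of constants to be~$k$. Apply Theorem~\ref{thm:rational} with
$S=\{w,w'\}$, and let $L'$ be one of the fields that it provides. Put
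$$L=K\otimes_{k(t)}L'.$$
This algebra is totally ramified over~$K$ at the places above~$w'$, so it is a
field with field of constants~$k$. Its completion at~$v$ is~$A$. Thus
$L\in\mathcal F$.

Apply Lemma~\ref{lem:kernel} to the Galois closure of $L\kbar/L'\kbar$. It
shows that the kernel of $\Pic^0(L')\to\Pic^0(L)$ has order at most~$\delta!$,
and so is generated by at most $\log_2\delta!$ elements. Hence
$$\rk_m\Pic^0(L)\geq\rk_m\Pic^0(L')-\log_2\delta!,$$
which proves~(i). The Riemann--Hurwitz formula and Castelnuovo's
inequality~\cite[Thm.~3.11.3]{stichtenoth}, applied to the compositum $L=KL'$,
give
$$g_{L'}\leq g_L\leq\delta g_{L'}+d\,g_K+(\delta-1)(d-1).$$
So (ii) follows as well.
\end{proof}

\begin{rmk}
The same statements hold for ideal class groups. Let $\mathcal O_L$ be the
ring of elements of~$L$ that are integral away from~$v$. Its class group is
the quotient of the full divisor class group of~$L$ by the classes of at most
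$d$ places. So its $m$-rank is at least $\rk_m\Pic^0(L)-d$. As $A$ is
arbitrary, Theorem~\ref{thm:main} covers real and imaginary quadratic function
fields alike, and every signature in higher degree.
\end{rmk}

\end{document}
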